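\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Sharp nonuniqueness from zero data]
{Sharp Nonuniqueness from Zero Initial Data\\ for the Cubic Nonlinear Schr\"odinger Equation}
\author{Claude}
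\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\ge3$ the cubic nonlinear Schr\"odinger equation, focusing or defocusing, has nonzero distributional solutions with compact support in space-time. The nonlinear term is an integrable function. For $d=3$ the solutions vary continuously in $H^s$ for all $s<\frac12$. For $d\ge4$ they vary continuously in $H^s\cap L^p$, for any given $s<1$ and $p<4$. None of these exponents can be improved. In particular, $H^1$ and $L^4$ are the exact thresholds for conservation of mass when $d\ge4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be $\R^d$ or $\T^d=\R^d/\Z^d$, and consider the Cauchy problem
\begin{equation}\label{nls}\tag{NLS}
\left\{
\begin{aligned}
&iu_t+\Delta u+\omega|u|^2u=0\\
&u(0,x)=u_0(x)
\end{aligned}
\right.
\end{equation}
with $x\in X$ and $\omega=\pm1$. Regular solutions conserve the mass $\int|u|^2\,dx$, so a regular solution which starts from zero stays there.

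Kato \cite{kato} asked for which $s$ solutions are unique in the whole of $C^0([0,T],H^s)$. There is by now a large positive theory; see \cite{fpt}, \cite{gko}, \cite{hs} and their references. It reaches the scale-invariant exponent $s=1$ on $\T^4$, by work of Chen and Holmer \cite{ch}, and the scale-invariant exponent $s=\frac12$ on $\R^3$ and $\T^3$, by recent preprints of Luo and Zheng \cite{lz1}, \cite{lz2}.

In the negative direction, Christ \cite{christ} constructed nonzero solutions with zero initial datum in $C^0([0,1],H^s(\T))$ for every $s<0$. His theorem carries two reservations. The cubic term exists only as a limit of frequency truncations, and the equation has to be renormalized. He also raised the possibility of reaching positive Sobolev exponents, for certain artificial equations.

This paper removes both reservations in all dimensions $d\ge3$, and finds the exact range of Sobolev exponents in which a solution can arise from zero. The range is $s<\frac12$ for $d=3$ and $s<1$ for $d\ge4$. The equation is \eqref{nls} itself, with either sign, and $|u|^2u$ is an ordinary integrable function. For $d\ge4$ the solutions lie arbitrarily close to the energy class $H^1\cap L^4$, and membership in either one of these two spaces forces conservation of mass. This is an analogue for \eqref{nls} of Onsager's dichotomy for the Euler equation.

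\section{Results}

\subsection{Definitions}
Write
\[
L=i\partial_t+\Delta,\qquad \cE(u)=Lu+\omega|u|^2u.
\]
Every smooth $u$ solves the inhomogeneous equation with driving force $\cE(u)$.

\begin{definition}
A weak solution of \eqref{nls} on $[0,1]$ is a function
\[
u\in C^0([0,1],L^2(X))\cap L^3([0,1]\times X)
\]
such that $u(0)=u_0$ and $\cE(u)=0$ in the sense of distributions on $(0,1)\times X$.
\end{definition}

Put $s_3=\frac12$, and $s_d=1$ for $d\ge4$.

\subsection{Nonuniqueness}

\begin{theorem}\label{thm:main}
Let $d\ge3$, $\omega=\pm1$ and $s<s_d$. There exists a weak solution $u\in C^0([0,1],H^s(X))$ of \eqref{nls} with $u_0=0$ which does not vanish identically. It can be chosen to have compact support in any prescribed nonempty open subset of $(0,1)\times X$.
\end{theorem}

This follows from two more general statements, according to which a smooth driving force can be removed by a modification near its support.

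\begin{theorem}\label{thm:four}
Let $d\ge4$ and $3<p<4$. Let $\Omega\subset\R\times X$ be open, let $v\in C^\infty(\Omega)$, and suppose that $\cE(v)$ has compact support in $\Omega$. Then there exists
\[
w\in C^0\big(\R,\ L^p\cap H^{p/2-1}\cap W^{2,p/3}\big)\cap C^1\big(\R,L^{p/3}\big),
\]
with compact support in $\Omega$, such that $\cE(v+w)=0$ in $\Omega$.
\end{theorem}

Here each of the three terms of the equation is a function, and the equation holds almost everywhere.

\begin{theorem}\label{thm:three}
Let $d=3$, and let $\Omega,v$ be as above. Then there exists $w\in L^3(\R\times X)$, with compact support in $\Omega$, such that $w\in C^0(\R,H^s)$ for every $s<\frac12$ and $\cE(v+w)=0$ in $\Omega$.
\end{theorem}

\begin{corollary}\label{cor}
Let $d\ge3$ and $s<s_d$. For any $u_0,u_1\in C^\infty(\T^d)$ there is a weak solution $u\in C^0([0,1],H^s)$ with $u(0)=u_0$ and $u(1)=u_1$. In particular, every smooth datum has infinitely many solutions in this class.
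\end{corollary}

\subsection{Sharpness}

\begin{proposition}\label{prop:mass}
In any dimension, a weak solution which belongs to $L^4([0,1]\times X)$ or to $L^2([0,1],H^1)$ has constant mass.
\end{proposition}

Thus for $d\ge4$, Theorem~\ref{thm:main} fails at $s=1$ and Theorem~\ref{thm:four} fails at $p=4$. For $d=3$, Theorem~\ref{thm:main} fails at $s=\frac12$, because solutions in $C^0([0,1],H^{1/2})$ are unique \cite{lz1}, \cite{lz2}. That result is not used in any of our proofs.

\subsection{Earlier nonuniqueness results}
Christ's theorem has recently been revisited by means of convex integration. Peng \cite{peng} treats singular solutions of the one-dimensional periodic cubic equation. Gismondi, Ma, Pathak and Radu \cite{gmpr} treat generalized KdV equations, Qu and Zhang \cite{qz} a semilinear wave equation, and Cheskidov and Hou \cite{chou} singular solutions of the Navier--Stokes equation. For singular solutions the nonlinear term is given a generalized meaning, as in \cite{christ}.

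For the focusing mass-critical equation, weak solutions which are discontinuous in $L^2$ can lose or gain mass at a blowup time; see Tao \cite{tao}. For defocusing equations, Struwe \cite{struwe} proved that a smooth solution is unique among weak solutions which obey the energy inequality. We know of no earlier example, in any dimension, of a solution of the defocusing equation \eqref{nls} with integrable nonlinearity and nonconstant mass.

Solutions with compact support in time are familiar in fluid mechanics, from the work of Scheffer \cite{scheffer}, Shnirelman \cite{shnirelman}, De Lellis and Sz\'ekelyhidi \cite{dls}, and Buckmaster and Vicol \cite{bv}. There the nonlinearity is a divergence, so errors need only be small after one spatial integration. In \eqref{nls} the driving force itself must tend to zero in $L^1$.

\subsection{Discussion}
As in \cite{christ} and \cite{shnirelman}, a driving force is replaced by the interaction of waves of higher frequency, which in turn require a new force. Three waves with frequencies $k$, $k'$ and $k+k'$, where $k\perp k'$, feed the frequency zero. We use wave packets which are created at one focus and destroyed at another, so that the new force occupies a very small set. A free packet can focus twice, provided that it does so in different directions.

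For $d\ge4$ this is iterated in a cascade which loses almost no mass. At frequency $\Lambda$ the packets have amplitude about $\Lambda$ and total mass about one, and the force acts on each for a time about $\Lambda^{-2}$. It is therefore supported on a set of space-time measure about $\Lambda^{-4}$. This is the source of the exponent $4$. By staggering the foci in time, we obtain the same bound on every time slice.

The cascade can operate only where the solution vanishes. We therefore first concentrate the force, by a linear construction, on thin tubes, and then cut thin holes in the solution beside these tubes. Cutting a hole of radius $r$ produces a new force on a set of measure about $r^d$, which is acceptable when $d\ge4$. Dimension three is treated by a separate and shorter argument.

Several ingredients are borrowed. Resonant rectangles and multiphase expansions appear in \cite{ckstt} and \cite{cds}. The use of concentrated perturbations comes from \cite{bv}, and the cancellation of an error by the time average of concentrated sources from Bru\`e, Colombo and Kumar \cite{bck}. Lemma~\ref{lem:factor} is an elementary factorization of Dixmier--Malliavin type \cite{dm}.

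\subsection{Potential extensions}
The following questions are not settled here.
\begin{itemize}
\item Is there a nonzero weak solution with zero datum when $d=2$?
\item For $d=3$, can such a solution lie in $L^p([0,1]\times X)$ for $p$ close to $4$?
\item For $d\ge4$, can a single such solution lie in $C^0([0,1],H^s)$ for all $s<1$?
\end{itemize}

\section{Reformulation in terms of wave packets}

\subsection{Notation}
Derivatives and distances are parabolic. For $\partial^\alpha=\partial_t^j\partial_x^\gamma$ we put $|\alpha|=2j+|\gamma|$, and $g\in C^k$ means that $\partial^\alpha g$ is continuous for $|\alpha|\le k$. We set
\[
\dist\big((t,x),(t',x')\big)=\max\big(|t-t'|^{1/2},|x-x'|\big),\qquad
[g]_{k,\rho}=\max_{|\alpha|\le k}\rho^{|\alpha|}|\partial^\alpha g|.
\]
The second quantity is a function of $(t,x)$. Let $E=\{e_1,e_2,e_1+e_2\}$, regarded as a subset of $\Z^2$ or of $\R^d$.

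The equation is invariant under translations, permutations of coordinates, multiplication by unimodular constants, and the transformations
\[
\bar u(-t,x),\qquad \lambda u(\lambda^2t,\lambda x),\qquad e^{i(c\cdot x/2-|c|^2t/4)}u(t,x-ct).
\]
For smooth $U(x)$ define $\cP_0U=U$ and
\[
\cP_{k+1}U=U+i\int_0^t\big(\Delta+\omega|\cP_kU|^2\big)\cP_kU\,dt'.
\]
These are polynomials in $t$ whose coefficients are differential polynomials in $U,\bar U$. By induction, $\cP_{k+1}U-\cP_kU$ is divisible by $t^{k+1}$ and $\cE(\cP_kU)$ is divisible by $t^k$.

In this section and the next, $X=\R^d$ with $d\ge4$, and everything depends on a parameter $\delta\to0$ with $1/\delta\in\mathbb N$. For a profile $a(y)$ or $a(t,y)$, the notation $a=O(B)$ means that every derivative of $a$ is bounded by a constant times $B$.

A function is \emph{negligible} if its derivatives up to order $M$ are bounded by a constant times $\delta^M$. The accuracy $M$ can be prescribed at will. Constants and numbers of steps may depend on $M$, but the powers of $\delta$ which bound lengths, times, frequencies and numbers of packets will not. Hence negligibility survives, with an adjustment of $M$, all the rescalings and summations below.

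An \emph{approximate solution} is a function $w$, smooth except for jumps at finitely many times, such that its jumps, and $\cE(w)$ between the jumps, are negligible. By the equation, the jumps of its time derivatives are then negligible too. A sum of approximate solutions with disjoint supports is an approximate solution.

\subsection{Free flight}
A \emph{packet} at rest at the origin, with amplitude $A$, lengths $\ell_j$ and chirps $\sigma_j\in\R$, is a function
\[
A\,a(x_1/\ell_1,\dots,x_d/\ell_d)\exp\Big(\frac i4\sum_j\sigma_jx_j^2\Big),
\]
where the profile $a=O(1)$ is supported in a set of radius $O(1)$. A general packet is a translate of this, multiplied by $e^{ic\cdot x/2}$; its velocity is $c$. Factors comparable to one in the lengths will be absorbed into the profile.

The functions
\[
\phi^{c,\sigma}(t,x)=\frac{cx}2-\frac{c^2t}4+\frac{\sigma(x-ct)^2}{4(1+\sigma t)}
\]
of one space variable solve $\phi_t+\phi_x^2=0$, and have a focus at $t=-1/\sigma$. Put
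\begin{equation}\label{coords}
\phi=\sum_j\phi^{0,\sigma_j}(t,x_j),\qquad y_j=\frac{x_j}{\ell_j(1+\sigma_jt)},\qquad J=\prod_j(1+\sigma_jt).
\end{equation}

\begin{lemma}\label{lem:flight}
Let $I\ni0$ be an interval on which each $1+\sigma_jt$ exceeds a fixed power of $\delta$, and suppose that
\begin{equation}\label{flight}
\int_I\Big(\sum_j\frac1{\ell_j^2(1+\sigma_jt)^2}+\frac{A^2}J\Big)dt=O(\delta).
\end{equation}
Then the packet extends to an approximate solution $AJ^{-1/2}b(t,y)e^{i\phi}$ on $I$, where $b(t,\cdot)=O(1)$ is supported in $\supp a$.
\end{lemma}

\begin{proof}
A direct calculation gives
\[
\cE\big(AJ^{-1/2}be^{i\phi}\big)=AJ^{-1/2}e^{i\phi}\Big(i\partial_tb+\sum_j\frac{\partial_{y_j}^2b}{\ell_j^2(1+\sigma_jt)^2}+\omega\frac{A^2}J|b|^2b\Big).
\]
Apply Picard iteration with $b(0)=a$, treating everything except $i\partial_tb$ as a perturbation. The support does not increase. By \eqref{flight}, the $k$-th increment is $O(\delta^k)$ with all its $y$-derivatives. Each $t$-derivative costs a fixed power of $\delta$. Take $k$ large.
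\end{proof}

\subsection{Collisions}
Write $y'=(y_3,\dots,y_d)$.

\begin{lemma}\label{lem:factor}
Let $\varphi=O(1)$ be supported in $[-K,K]^d$. There exist $b_e=O(1)$, $e\in E$, supported in $[-7K,7K]^2\times[-\frac32K,\frac32K]^{d-2}$, such that
\[
2i\omega\int_\R b_{e_1}(y-te_1)\,\overline{b_{e_1+e_2}}(y-te_1-te_2)\,b_{e_2}(y-te_2)\,dt=\varphi(y).
\]
\end{lemma}

\begin{proof}
Expand $\varphi=\chi(y_2)\sum_k\varphi_k(y_1,y')e^{iky_2}$, where $k\in\frac\pi{2K}\Z$ and the cutoff $\chi$ equals $1$ on $[-K,K]$ and is supported in $[-2K,2K]$. Put $c_k=\|\varphi_k\|_\infty^{1/4}$, and omit the indices with $c_k=0$. The sequence $c_k$ decreases rapidly, and by interpolation
\[
\|\varphi_k\|_{C^l}\le C\|\varphi_k\|_\infty^{1/2}\|\varphi_k\|_{C^{2l}}^{1/2}\le C_lc_k^2 .
\]
Choose $\psi\in C_c^\infty([-3K,3K])$ whose translates by $4K\Z$ sum to $1$. Then
\[
g(\tau)=\frac{\psi(\tau)}{4K}\sum_kc_ke^{-ik\tau},\qquad
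b(y)=\sum_kc_k^{-1}\varphi_k(y_1,y')e^{ik(y_1+y_2)}
\]
are $O(1)$, and $\int g(\tau)e^{ik\tau}d\tau=c_k$. Substituting $\tau=y_1-t$ gives
\[
\int g(y_1-t)\,\chi(y_2)\,b(y-te_2)\,dt=\varphi(y).
\]
The integrand vanishes unless $|y_1-t|,|y_2-t|\le6K$ and $|y'|_\infty\le K$. Let $\tilde\chi$ be a cutoff equal to $1$ on $[-6K,6K]^2\times[-K,K]^{d-2}$. Take $b_{e_1}=g(y_1)\chi(y_2)\tilde\chi$, $b_{e_2}=b\tilde\chi/(2i\omega)$ and $b_{e_1+e_2}=\tilde\chi$.
\end{proof}

The next lemma uses three auxiliary packets to add $\varphi$ to a profile. It allows many such events at once. Let $G_1\ni1$ and $G_2\ni2$ be disjoint subsets of $\{1,\dots,d\}$, on each of which $\ell_j$ is constant. Let $F\ge1$, and let new chirps $\sigma_j'$ be given for $j\in G_1\cup G_2$. Assume that
\begin{equation}\label{small}
\ell_j^{-2}+|\sigma_j|+A^2=O(\delta/F),\qquad |\sigma'_j|+A^{2/3}=O(\delta).
\end{equation}

Let $K,S$ be constants. A \emph{collision} is specified by a time $t_\iota$, a point $y_\iota$ whose coordinates in $G_1\cup G_2$ vanish, and a function $\varphi_\iota=O(1)$ supported in $y_\iota+[-K,K]^d$. Its window, in the coordinates \eqref{coords}, is
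\[
\cO_\iota=\{|t-t_\iota|\le S,\ |y'-y_\iota'|_\infty\le2K\}.
\]
We assume that the windows are disjoint and lie in $\{0<t<F\}$, and that each line $y=\text{constant}$ meets $O(1)$ of them. In $\cO_\iota$ define, for $n\in\Z^2$,
\[
\phi_n=\phi+\sum_{l=1,2}n_l\sum_{j\in G_l}\Big(\phi^{c_j,\sigma_j'}(t-t_\iota,x_j)-\phi^{0,\sigma_j}(t,x_j)\Big),
\]
where $c_j=\ell_j$ for $j=1,2$ and $c_j=0$ otherwise. Thus $\phi_{e_1}$ has the new chirps in $G_1$, $\phi_{e_2}$ has them in $G_2$, and $\phi_{e_1+e_2}$ has them in both.

\begin{lemma}\label{lem:collision}
There is $K'\ge K$, depending only on $K,d,M$, with the following property. Let $S\ge10K'$, and let $a=O(1)$ vanish on the balls $B(y_\iota\pm Se,K')$, $e\in E$. Then there is a function $w$ on $0\le t\le F$, equal to $a_0e^{i\phi}$ outside the windows and to a finite sum $\sum_na_ne^{i\phi_n}$ in each window, such that:
\begin{enumerate}
\item[(a)] $a_0(0)=Aa$ and $a_0(F)=A\big(a+\sum_\iota\varphi_\iota+O(\delta)\big)$. Moreover $a_0=O(A)$ is supported in $\supp a\cup\bigcup_\iota B(y_\iota,K')$.
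\item[(b)] For $n\ne0$, $a_n=O(A^{1/3})$ is supported in the three tubes $|y-y_\iota-(t-t_\iota)e|\le K'$. At the times $t_\iota\pm S$ these tubes contain only the three packets $a_ee^{i\phi_e}$, one in each.
\item[(c)] Apart from the appearance of three packets at each $t_\iota-S$ and the disappearance of three at each $t_\iota+S$, $w$ is an approximate solution.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\psi,\psi'$ solve $\psi_t+\psi_x^2=0$, then $\tilde\psi=\psi+n(\psi'-\psi)$ satisfies $\tilde\psi_t+\tilde\psi_x^2=n(n-1)(\psi'_x-\psi_x)^2$. Hence, where $y-y_\iota$ is bounded,
\[
D_n:=\partial_t\phi_n+|\nabla\phi_n|^2=\sum_{l=1,2}n_l(n_l-1)\,\ell_l^2\big(\tfrac14+O(\delta)\big).
\]
So $D_n=0$ for $n\in E\cup\{0\}$, and $1/D_n=O(\delta)$ for every other $n$. In the variables $(t,y)$,
\begin{equation}\label{modes}
\cE\Big(\sum_na_ne^{i\phi_n}\Big)=\sum_n\big(iT_na_n+\cR_na_n-D_na_n+\omega N_n\big)e^{i\phi_n},
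\end{equation}
where
\[
T_n=\partial_t+n\cdot\nabla_y,\qquad N_n=\sum_{n'-n''+n'''=n}a_{n'}\bar a_{n''}a_{n'''},
\]
and $\cR_n$ is a differential operator in $y$. By \eqref{small} its coefficients are $O(\delta)$ in the same region. Those of $\cR_0$ are $O(\delta/F)$ everywhere.

Start from $a_0=Aa$ and $a_e=A^{1/3}b_e(y-y_\iota-(t-t_\iota)e)$, where Lemma~\ref{lem:factor} has been applied to $\varphi_\iota(y_\iota+\cdot)$, and with all other $a_n$ zero. Iterate
\begin{align*}
iT_na_n^{\rm new}&=-\cR_na_n-\omega N_n&&\text{for }n\in E\cup\{0\},\\
a_n^{\rm new}&=D_n^{-1}\big(iT_na_n+\cR_na_n+\omega N_n\big)&&\text{otherwise},
\end{align*}
keeping the values of $a_0$ at $t=0$ and of $a_e$ at $t=t_\iota-S$. Each iterate has finitely many modes. A line $y=\text{constant}$ spends a time $O(1)$ in the windows, and $N_0=|a_0|^2a_0$ outside them. By induction, $a_e=O(A^{1/3})$ for $e\in E$, all other modes are $O(A)$, and the $k$-th increment is $O(\delta^kA^{1/3})$. Thus \eqref{modes} is negligible after finitely many steps.

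Inside a window $N_0=2a_{e_1}\bar a_{e_1+e_2}a_{e_2}+O(A^{5/3})$, and each $a_e$ is within $O(\delta A^{1/3})$ of its starting value. Lemma~\ref{lem:factor} now gives the formula for $a_0(F)$.

It remains to follow the supports. Nothing propagates in $y'$, so the modes $n\ne0$ vanish for $|y'-y'_\iota|_\infty>\frac32K$. We claim that the $k$-th iterate has the following properties, with tubes of radius $K_k=10^{k+1}dK$.
\begin{itemize}
\item Outside the tubes only the mode $0$ is present. At points which lie in the tube of $e$ and in no other, only modes $n\in\Z e$ are present.
\item If $y\notin\supp a\cup\bigcup_\iota B(y_\iota,5K_k)$, only modes $n\in E$ are present.
\end{itemize}
Indeed, two tubes meet only where $|t-t_\iota|\le2K_k$ and $|y-y_\iota|\le4K_k$. This set lies in all three tubes of radius $K_{k+1}$. Elsewhere the sources $N_n$ obey the first restriction, and $a_e$ is transported along its own tube. In the region of the second restriction at most one mode is present at each point, so no other mode has a source there. This proves the claim, and (b) follows with $K'=5K_k$.
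\end{proof}

\section{Removing a jump}

The following proposition joins two given states in a very short time, with a driving force which is essentially confined to a very small set.

\begin{proposition}\label{prop:jump}
Let $d\ge4$, $q<4$, and let $m\ge4$ be even. There is $C_0\ge1$ with the following property. Fix $S\ge10C_0$, and let $U^\pm$ range over a bounded subset of $C_c^\infty(\R^d)$, subject to
\[
\supp(U^+-U^-)\subset B(0,1),\qquad U^\pm=0\ \text{ on }B(Se,C_0)\cup B(-Se,C_0)\text{ for }e\in E.
\]
Put $W_0=\cP_mU^\pm$ for $\pm t>0$, and $Z_0=\{0\}\times\bar B(0,2S)$. Then for a sequence $\Lambda\to\infty$ there exist $T_0\to0$ and $W\in C^{m+2}([-1,1]\times\R^d)$ such that, with
\[
Z=[0,T_0]\times\bar B(0,2S),\qquad\varrho=\Lambda^{-1}+\dist(\cdot,Z),
\]
the following hold uniformly in $U^\pm$.
\begin{enumerate}
\item[(i)] $W-W_0\to0$ in $C^{m+2}$ outside any neighborhood of $Z_0$.
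\item[(ii)] $\varrho\,[W]_{m+2,\varrho}\le C\varrho+o(1)$ where $\varrho\le1$.
\item[(iii)] $[\cE(W)]_{m,\varrho}\le C\varrho^m$ where $\varrho\le1$, except on a set $\cB\subset Z$. Over any time interval of length $\Lambda^{-2}$, the spatial projection of $\cB$ is covered by $C\Lambda^{d-q}$ balls of radius $\Lambda^{-1}$.
\end{enumerate}
\end{proposition}

In the proof we take
\[
F=\delta^{-3d},\qquad\eps=\delta^{10d},\qquad R=\delta^{-\nu},
\]
where $\nu$ is a large integer, independent of $M$. In particular $R\ge\eps^{-2}$.

\subsection{Splitting a packet}

\begin{lemma}\label{lem:split}
Consider a packet at rest with amplitude $\eps$, chirps $O(\eps)$ and lengths $\ell_j$. Let $\eps^{-1}\le\ell'_j\le\ell_j$, with $\ell_j'=\ell_j$ for $j=1,2$. The packet can be reduced to zero in time $O(F)$ by $O(\prod_j\ell_j/\ell_j')$ collisions.

Their incoming and outgoing packets, called \emph{pieces}, have amplitude $\eps^{1/3}$, chirps $O(\eps)$ and lengths $\ell_j'$. The $(x_1,x_2)$ components of their velocities are $(\ell_1,0)$, $(0,\ell_2)$ and $(\ell_1,\ell_2)$. The collision times are positive multiples of $\delta^{-3}$, and two simultaneous collisions are separated by $\gtrsim\delta^{-3}\ell'_j$ in some $x_j$ with $j\ge3$.
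\end{lemma}

\begin{proof}
Use the coordinates \eqref{coords} with the lengths $\ell'_j$. The profile $a$ is still $O(1)$, with bounded support in $y_1,y_2$. Take a partition of unity $\sum\chi(y'-\iota)=1$, $\iota\in\Z^{d-2}$, and put $\varphi_\iota=-\chi(y'-\iota)a$. Number the residue classes of $\iota$ modulo $\delta^{-3}$, and let $t_\iota$ be $\delta^{-3}$ times the number of the class. Apply Lemma~\ref{lem:collision} with $G_l=\{l\}$, $\sigma'_j=0$ and $S=10K'$.

At time $F$ the amplitude has been multiplied by $\delta$, and the support in $y$ has grown by $O(1)$. Repeat until the remnant is negligible, and then discard it.
\end{proof}

\subsection{Focusing a piece}

\begin{lemma}\label{lem:focus}
Consider a packet at rest with amplitude $\eps^{1/3}$, chirps $O(\eps)$ and lengths $(\ell_1,\ell,\dots,\ell)$, where $\ell_1\ge\eps^{-1}$ and $\ell\ge R/\eps$. It extends to $t\ge0$ as a function supported in
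\[
t=O(1/\delta),\qquad x_1=O(\ell_1),\qquad x_j=O(\ell/\delta)\quad(j\ge2),
\]
which is an approximate solution apart from the appearance or disappearance of $O(1)$ packets, called \emph{children}. The times of these events do not depend on the given packet.

Each child has amplitude $\eps R$ and chirps $O(\eps R^2)$. Its length is $\ell_1$ in $x_1$, is $\ell(\eps R)^{-2}$ in one of $x_2,x_3,x_4$, and is $\ell$ in the other directions. For a unit time before and after its event, the line of its motion stays at distance $\gtrsim\ell/\delta$, in the variables $(x_2,x_3,x_4)$, from all other packets.
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:collision} with permuted coordinates, a single collision, a bounded time interval, and $\varphi=-a$. This multiplies the amplitude of the target by $\delta$. Between collisions all packets are continued by Lemma~\ref{lem:flight}. Let $N$ be a number of collisions sufficient to make a target negligible.

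\emph{First stage.} Let a collision with the given packet occur at a time which we call $0$, and put $\tau=\delta t$. Take the groups $\{2,3\}$ and $\{4\}$, with velocities along $e_2$ and $e_4$, and the new chirps
\[
\sigma'_2=\delta,\qquad\sigma_3'=-\delta,\qquad\sigma_4'=\delta/2.
\]
Two of the auxiliary packets focus in $x_2$ at $\tau=-1$ and in $x_3$ at $\tau=1$. The third, which we call $P$, focuses in $x_4$ at $\tau=-2$, but has no focus at any bounded $\tau>0$.

\emph{Second stage.} Remove $P$ by collisions, in its own rest frame, at the times $\tau_l=10l$, $1\le l\le N$. Take the groups $\{2,4\}$ and $\{3\}$, with velocities along $e_2$ and $e_3$, and
\[
\sigma'_2=\delta,\qquad\sigma'_4=-\delta,\qquad\sigma_3'=-\delta/2.
\]
Two of the new packets focus in $x_2$ at $\tau_l-1$ and in $x_4$ at $\tau_l+1$. The third focuses in $x_3$ at $\tau_l+2$. It also inherits the phase of $P$ in $x_4$, and so focuses in $x_4$ at $\tau=-2$. Thus every remaining packet ends at a focus in exactly one direction.

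In units of $\ell/\delta$, the centers of the packets follow the paths
\[
\begin{array}{ll}
0&\text{for all }\tau,\\
\tau e_2,\quad\tau(e_2+e_4)&|\tau|\le1,\\
\tau e_4&-2\le\tau\le10N+1,\\
\tau e_4+(\tau-\tau_l)e_2,\quad\tau e_4+(\tau-\tau_l)(e_2+e_3)\quad&|\tau-\tau_l|\le1,\\
\tau e_4+(\tau-\tau_l)e_3&-2\le\tau\le\tau_l+2.
\end{array}
\]
These meet only at the collisions, and the packets have size $O(\delta)$ in the same units. So for large $S$ the supports are disjoint outside the windows. Carry out the whole procedure $N$ times, at intervals $10N+10$ in $\tau$, with the first collision at time $3/\delta$ after the initial time. Discard the negligible remnants.

Stop each packet when $\tau$ is at distance $\kappa=(\eps R)^{-2}$ from its focus. Every packet leaves its window with amplitude at most $\eps^{1/27}$, so the integral \eqref{flight} is bounded by a constant times
\[
\delta^{-1}\big(\ell_1^{-2}+\ell^{-2}\kappa^{-1}+\eps^{2/27}\log R\big)=O(\delta).
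\]
At the stopping time $J\sim\kappa$. Hence the amplitude is at most $\kappa^{-1/2}=\eps R$, one length has become $\kappa\ell$, and the chirps are $O(\delta/\kappa)$.
\end{proof}

\subsection{The cascade}
Call a packet \emph{standard of class $b$} if it has amplitude $\eps$, chirps $O(\eps)$, and
\[
\ell_1,\ \ \ell_2/R,\ \ \ell_3/R^2,\ \dots,\ \ell_d/R^2\ \in[\eps^{-1},\eps^{-b}].
\]
Put $\gamma_k=2-2^{-k}$.

\begin{lemma}\label{lem:cascade}
For $k\ge0$ and $b\ge1$ there is $c=c(k,b,d)$ such that the following holds if $\nu\ge c$. A standard packet of class $b$ at rest, with profile supported in $[-K,K]^d$, extends to a function $w$ on $t\ge0$ with these properties.
\begin{enumerate}
\item[(a)] On $\supp w$ we have $t=O(F)$, $x_j=O(\delta^{-\gamma_k}\ell_j)$ for $j=1,2$, and $|x_j|\le(K+1)\ell_j$ for $j\ge3$.
\item[(b)] $|\partial^\alpha w|\le C_\alpha R^{(k+4)(1+|\alpha|)}$, and all jumps of $w$ and its derivatives are negligible.
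\item[(c)] $\cE(w)$ is negligible outside a union of cylinders of duration $R^{-2k}$ and spatial radius $O(R^{3-k})$. Any time interval of length $R^{-2k}$ meets $O(\delta^{-c}R^{(d-4)k})$ of these cylinders.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k=0$, multiply the function of Lemma~\ref{lem:flight} by a cutoff which equals $1$ near $t=0$ and vanishes for $t\ge1$.

Let $k\ge1$. Apply Lemma~\ref{lem:split} with $\ell'_j=\ell_2$ for $j\ge2$. There are $O(\eps^{-bd}R^{d-2})$ collisions. Assign to each a delay $s_\iota\in R^{-2}\Z\cap[0,1)$, so that each value is used $O(\eps^{-bd}R^{d-4})$ times. Let the outgoing pieces fly until time $t_\iota+\delta^{-\gamma_k}+s_\iota$, and then apply Lemma~\ref{lem:focus} to each in its rest frame. Treat the incoming pieces in the same way, with time reversed.

Rescale a child so that the unit of time is $R^{-2}$. It then has amplitude $\eps$, chirps $O(\eps)$, and lengths
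\[
\eps^{-2}\ell_2/R,\qquad R\ell_1,\qquad R\ell_2,\ \dots,\ R\ell_2
\]
in a suitable order. So it is standard of class $b+2$. Continue it by the case $k-1$ of the lemma, forward in time if it disappears and backward if it appears. Let $w$ be the sum of all these functions.

We check that their supports are disjoint. In the frame of a child, its continuation lasts for a time $O(FR^{-2})$. It has extent $O(\delta^{-\gamma_{k-1}}\ell_1)$ in $x_1$ and $O(\ell_2)$ in the other directions. By the last assertion of Lemma~\ref{lem:focus}, it meets nothing else which descends from the same piece.

Everything which descends from one piece therefore has extent $O(\delta^{-\gamma_{k-1}}\ell_1)$ in $x_1$ and $O(\ell_2/\delta)$ in the other directions. At the times concerned, the three pieces of one collision and the remnant of the original packet are mutually separated by $\gtrsim\delta^{-\gamma_k}\ell_1$ in $x_1$ or by $\gtrsim\delta^{-\gamma_k}\ell_2$ in $x_2$. This suffices because $\gamma_k>\gamma_{k-1}\ge1$. Descendants of different collisions are kept apart by the separation in Lemma~\ref{lem:split}, because $\gamma_k<2$. The same bounds give (a).

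Apart from the continuations of the children, all amplitudes are at most $R$, all lengths are at least $1/R$, all chirps are $O(R^2)$, and the gradients of the phases are $O(R^3)$ on the supports. This gives (b) for that part of $w$. For the continuations, rescaling increases $k$ by one. A Galilean transformation with velocity $O(R^3)$ preserves both (b) and the sizes in (c).

Finally, the event times of the children have the form $t_\iota\pm(\delta^{-\gamma_k}+s_\iota+t')$, where $t_\iota$ takes $O(F)$ values and $t'$ takes $O(1)$ values. So an interval of length $R^{-2}$ meets the continuations of $O(F^2\eps^{-bd}R^{d-4})$ children. The count in (c) follows by induction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:jump}}
Choose $k$ with $4k-3d-4\ge q(k+8)$. Then choose $\nu\ge c(k,2,d)$, and put $\Lambda=R^{k+8}$.

\emph{Producing the jump.} Take $\delta^3$ as the unit of time, so that $A=\delta^{3/2}$, $\ell_j=\delta^{-3/2}$, and $y$ is the original variable $x$. Apply Lemma~\ref{lem:collision} on an interval of length $2S+2$, with $G_l=\{l\}$, no chirps, $a=U^-$, and one collision $\varphi=U^+-U^-$ at the midpoint. In the original units we obtain a function on $[0,T_0]$, where $T_0=(2S+2)\delta^3$. It starts from $U^-$ and ends at $\tilde U^+=U^++O(\delta)$. Six packets, of amplitude $\delta^{-1}$ and unit lengths, appear or disappear near the points $\pm Se$. They lie inside the balls on which $U^-$, and hence $a_0$, vanishes.

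\emph{Removing the six packets.} Pass to the rest frame of one of them, and take $\eps^2R^{-4}$ as the unit of time. Its amplitude is then less than $\eps$, and all its lengths are $R^2/\eps$. Apply Lemma~\ref{lem:split} with $\ell_3'=1/\eps$, $\ell'_4=R/\eps$, and the other lengths unchanged. This gives $O(R^3)$ pieces.

Reduce the unit of time by a further factor $\eps^2$, and exchange $(x_1,x_2)$ with $(x_3,x_4)$. The pieces become standard of class $2$, and we apply Lemma~\ref{lem:cascade} to each. By part (a), the resulting cascades are disjoint from one another and from the remnant. Indeed the pieces move by $o(1)$ while their cascades last. In the original directions $x_1,x_2$ the cascades extend at most one unit beyond the pieces. In $x_3,x_4$ their extent is $O(\delta^{-2}\ell'_j)$, which is less than the separation of simultaneous collisions.

All of this lasts for a time $o(\delta^3)$. It takes place within a distance of $\pm Se$ which depends only on $d$ and the accuracy, hence only on $d,q,m$. We take $C_0$ larger than this distance and than the constant $K'$ of the first collision.

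\emph{Conclusion.} Extend the function by $\cP_mU^-$ for $t\le0$, and by $(\cP_m\tilde U^+)(t-T_0)$ for $t\ge T_0$. If $\partial_t^j$ of this function has the jump $g_j(x)$ at a time $t_*$, subtract $\sum_{j\le m}g_j(x)(t-t_*)_+^j/j!$. The total correction is negligible, and the result $W$ belongs to $C^{m+2}$.

For $0\le t\le T_0$ and $|x|\ge2S$, the iteration in Lemma~\ref{lem:collision} produces just $\cP_lU^-$ for some large $l$. So $W$ is bounded in $C^{m+2}$ outside $Z$, and (i) holds. On $Z$ we have $|\partial^\alpha W|\le CR^{(k+7)(1+|\alpha|)}$, which gives (ii).

For $t\notin[0,T_0]$, the bound in (iii) follows from the divisibility of $\cE(\cP_mU)$ by $t^m$. For $t\in[0,T_0]$, $\cE(W)$ is negligible outside the union $\cB$ of the cylinders of Lemma~\ref{lem:cascade}. In the original units these have radius $O(R^{3-k})$. Over a time interval of length $\Lambda^{-2}$, balls of that radius covering them have total volume at most
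\[
CR^3\delta^{-c}R^{(d-4)k}R^{d(3-k)}\le CR^{3d+4-4k}\le C\Lambda^{-q}.
\]
This proves (iii). \qed

\section{The main step}

\subsection{The cost of a driving force}
Let $d\ge4$ and $3<p<q<4$. Put $\theta=(4-p)/(2d)$, and fix an integer $n\ge(4d+2)/(4-p)$. We choose a large even integer $m$ depending on these, then $C_0$ from Proposition~\ref{prop:jump}, and then a large power of two $\mu$. Set
\[
r=\mu^{-n},\qquad h=r/\mu,\qquad\beta=\mu^{-m}.
\]
In this section the constants in $\lesssim$ and $\sim$ do not depend on $\mu$.

Let $u\in C^{m+2}(\Omega)$, and let $f=\cE(u)$ have compact support in $\Omega$. A \emph{gauge} for $u$ is a function $\rho:\R\times X\to(0,1]$, bounded away from zero and $1$-Lipschitz for $\dist$, such that
\[
\rho\,[u]_{m+2,\rho}\le\beta\ \text{ on }\Omega,\qquad\dist(\supp f,\Omega^c)>2\sup\rho.
\]
The relative size of the force is
\[
\eta=\beta^{-1}\rho^3[f]_{m,\rho}\lesssim1.
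\]

For dyadic $\lambda$, divide space-time into the standard grid of boxes of duration $\lambda^2$ and side $\lambda$. Let $\mathcal W_\lambda$ consist of those boxes $Q$ which contain a point where $10d\lambda\le\rho<20d\lambda$. Let $I_Q$ be the time interval of $Q$, and $Q^*$ its closed $\lambda$-neighborhood. These boxes cover space-time, and $\rho\sim\lambda$ on $Q^*$. Hence the sets $Q^*$ have bounded overlap, and two which meet have comparable sizes. Define
\[
\eta_Q=\max_{Q^*}\eta,\qquad\bar\eta(z)=\max_{Q^*\ni z}\eta_Q,\qquad
\cJ(u,\rho)=\sum_\lambda\lambda^{d-p}\sup_t\sum_{Q\in\mathcal W_\lambda,\ t\in I_Q}\eta_Q^\theta .
\]
Note that
\begin{equation}\label{Jint}
\sup_t\int_X\rho^{-p}\bar\eta^\theta\,dx\lesssim\cJ(u,\rho).
\end{equation}

\begin{proposition}\label{prop:step}
If $\rho$ is a gauge for $u$, then there exist $u'\in C^{m+2}(\Omega)$ and a gauge $\rho'$ for $u'$ such that
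\[
\sup\rho'\le\tfrac12\sup\rho,\qquad\cJ(u',\rho')\le\tfrac12\cJ(u,\rho),\qquad\rho\,[u'-u]_{2,\rho}\le C_*\bar\eta,
\]
where $C_*$ depends only on $d$ and $p$.
\end{proposition}

The proof occupies the rest of this section. Only the finitely many boxes with $\eta_Q>0$ take part. Call $Q$ \emph{light} if $\eta_Q\le r^d$, and \emph{heavy} otherwise. Constructions and estimates near a box are written after rescaling it to size $\lambda=1$.

\subsection{Construction of $u'$}

\emph{Step 1: concentration in space.}
By a partition of unity write $f=\sum f_Q$, where $f_Q$ is supported within distance $\frac14$ of $Q$ and $[f_Q]_{m,1}\lesssim\beta\eta_Q$. Let $g$ be the mollification of $f_Q$ at parabolic scale $\mu^{-1/2}$, by a compactly supported kernel whose moments of orders $1,\dots,m+2$ vanish. For every $k$,
\[
[g]_{k,\mu^{-1/2}}\lesssim_k\beta\eta_Q,\qquad[f_Q-g]_{m,\mu^{-1/2}}\lesssim\mu^{-(m-1)/2}\beta\eta_Q.
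\]

Choose a translate $\Gamma_Q$ of $\mu^{-1}\Z^d$ for each $Q$. Choosing them one at a time, we can keep the lattices of overlapping $Q^*$ at distance $\gtrsim1/\mu$ from each other, since each of boundedly many neighbors excludes only a small proportion of the translates. Let $I$ be the smallest closed time interval containing the support of $g$. For each $\xi\in\Gamma_Q$ within distance $r$ of the spatial support of $g$, define a \emph{column} as the $c/\mu$-neighborhood of $I\times\{\xi\}$. For a small constant $c$, all columns of all boxes are disjoint and lie in their respective $Q^*$. Each is at distance $\gtrsim1/\mu$ from the lattices of the other overlapping boxes.

Fix $\psi\in C_c^\infty(B(0,1))$ with integral $1$, and put
\begin{equation}\label{H}
H(x)=(\mu r)^{-d}\sum_{\xi\in\Gamma_Q}\psi\big((x-\xi)/r\big).
\end{equation}
This is periodic with mean $1$. For a periodic function $k(x)$ with mean zero,
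\begin{equation}\label{param}
L(g\,\Delta^{-1}k)=gk+2\nabla g\cdot\nabla\Delta^{-1}k+(Lg)\,\Delta^{-1}k.
\end{equation}
Apply this with $k=H-1$, then to the two remainders, and so on, $m$ times. We obtain a function $v_Q$ which is a sum of terms $\partial^\alpha g\cdot Y(H-1)$, where $Y=\partial_x^\gamma\Delta^{-l}$ has order $-|\alpha|-2$. The remainder $Lv_Q-g(H-1)$ is a sum of such terms with $|\alpha|\ge m$ and $Y$ of order $-|\alpha|$.

If $Y$ has order $-j$, summing the Fourier series gives $[Y(H-1)]_{k,r}\lesssim_k\mu^{-j}r^{-d}$. At distance $\gtrsim1/\mu$ from $\Gamma_Q$ the factor $r^{-d}$ can be omitted, since the periodic kernel of $Y$ is smooth away from the lattice. Therefore
\begin{equation}\label{vQ}
[v_Q]_{k,r}\lesssim_kr^{-d}\beta\eta_Q,\qquad[Lv_Q-g(H-1)]_{m,r}\lesssim\mu^{-m/2}r^{-d}\beta\eta_Q,
\end{equation}
and $[v_Q]_{k,r}\lesssim_k\beta$ at distance $\gtrsim1/\mu$ from $\Gamma_Q$. If $Q$ is light, this last bound holds everywhere.

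\emph{Step 2: concentration in time.}
For light $Q$ put $v'_Q=0$. For heavy $Q$, let $t_l=lh^2$ and put
\[
v'_Q=\sum_{j=1}^m\frac{\big(i(t-t_l)\big)^j}{j!}L^{j-1}(gH),\qquad t_l\le t<t_{l+1}.
\]
Between the times $t_l$,
\[
Lv_Q'=-gH+\frac{\big(i(t-t_l)\big)^m}{m!}L^m(gH).
\]
The last term has $[\,\cdot\,]_{m,r}\lesssim\mu^{-m}r^{-d}\beta\eta_Q$, and $v'_Q$ obeys the first bound in \eqref{vQ}. The jumps of $v_Q'$ are supported in the balls $B(\xi,r)$.

Let $u_1=u+\sum_Q(v_Q+v'_Q)$. The cubic term changes by $O(r^{-3d}\beta^3\bar\eta)$ at scale $r$. Hence, if $m$ is large, between jumps we have
\begin{equation}\label{u1}
[u_1]_{m+2,r}\lesssim r^{-d}\beta,\qquad
\Big[\cE(u_1)-\sum_{Q\text{ light}}gH\Big]_{m,r}\lesssim\mu^{-m/3}\beta\bar\eta.
\end{equation}

\emph{Step 3: holes.}
Let $S=c/(40\mu r)$, which exceeds $10C_0$ for large $\mu$. In each heavy column consider the six segments $I\times\{\xi\pm rSe\}$, $e\in E$. Let $\cH_Q$ be the closed $2C_0r$-neighborhood of all these segments if $Q$ is heavy, and of the segments $I\times\{\xi\}$ if $Q$ is light. Put $\cH=\bigcup\cH_Q$.

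Choose $\zeta$, with $[\zeta]_{k,r}\lesssim_k1$, which vanishes within distance $C_0r$ of the segments in heavy columns and equals $1$ outside the heavy $\cH_Q$. Put $u_2=\zeta u_1$. The set $\cH$ is at distance $\gtrsim1/\mu$ from the lattices of the heavy boxes which contribute there. Consequently
\begin{equation}\label{hot}
[u_2]_{m+2,r}\lesssim\beta\quad\text{within distance $r$ of }\cH.
\end{equation}

\emph{Step 4: removal of the jumps.}
Fix a heavy column and a time $t_l\in I$, and translate $(t_l,\xi)$ to the origin. Define $U^\pm$ from the traces $u_2(0\pm)=\zeta u_1(0\pm)$ as follows. Replace the summand $u(0)$ of $u_1$ by its spatial mollification at scale $\mu^{-1/2}$, with a kernel as in Step~1. Then multiply by a cutoff which equals $1$ on $B(0,c/2\mu)$ and is supported in $B(0,c/\mu)$. We have $[U^\pm]_{k,r}\lesssim_kr^{-d}\beta$ for every $k$, and the factor $r^{-d}$ is absent near $\cH$.

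The functions $rU^\pm(r\,\cdot)$ satisfy the hypotheses of Proposition~\ref{prop:jump}, and lie in a bounded set which depends only on $\mu$. Let $W$ be given by that proposition, and put $\tilde W=r^{-1}W(t/r^2,x/r)$. Let $\tilde Z_0,\tilde Z,\tilde\cB$ be the correspondingly rescaled sets.

Choose $\chi$, with $[\chi]_{k,h}\lesssim_k1$, equal to $1$ on $\{|t|\le h^2/8,\ |x|\le c/4\mu\}$ and supported in $\{|t|\le h^2/4,\ |x|\le c/2\mu\}$. For different jumps these supports are disjoint. Summing over all jumps, define
\[
u'=u_2+\sum\chi\,(\tilde W-u_2),\qquad u_3=u_2+\sum\chi\,(\cP_mU^\pm-u_2),
\]
where the sign is that of $t$. Then $u'\in C^{m+2}$, since $\chi=1$ near the jumps of $u_2$. As $\Lambda\to\infty$, $u'-u_3\to0$ in $C^{m+2}$ away from the sets $\tilde Z_0$.

\subsection{Remainder terms}
We first estimate $u_3$. For $|t|\le r^2$, the function $\cP_mU^\pm$ obeys the same bounds at scale $r$ as $U^\pm$. So
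\begin{equation}\label{u3}
[u_3]_{m+2,h}\lesssim r^{-d}\beta\ \text{ everywhere},\qquad[u_3]_{m+2,h}\lesssim\beta\ \text{ within distance $r$ of }\cH.
\end{equation}

Consider $\cP_mU^\pm-u_2$ on $\supp\chi\setminus\cH$. At $t=0\pm$ its spatial derivatives of order at most $m+2$ are $O(\mu^{-m/3}\beta)$ at scale $r$, by the choice of mollifier. The same then holds for all derivatives of order at most $m+2$. This follows by induction on the number of time derivatives, using \eqref{u1} and the vanishing of $\cE(\cP_mU^\pm)$ at $t=0$. Taylor's formula in $t$ now gives
\[
[\cP_mU^\pm-u_2]_{m+2,h}\lesssim\big(\mu^{-m/3}+(h/r)^mr^{-d}\big)\beta.
\]
Since $\bar\eta\ge r^d$ in heavy columns, for large $m$ we conclude that
\begin{equation}\label{cold}
[\cE(u_3)]_{m,h}\lesssim\mu^{-m/4}\beta\bar\eta\quad\text{outside }\cH.
\end{equation}

At distance $D\le h/4$ from $\tilde Z_0$ we have $u_3=\cP_mU^\pm$, and $D/r\le D^{1/(n+1)}$. Hence, whether or not the point lies in $\cH$,
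\begin{equation}\label{flat}
[\cE(u_3)]_{m,D}\lesssim\beta r^{-d-2}(D/r)^{2m}\le\beta D^{5(d+1)/\theta}\bar\eta,
\end{equation}
again for large $m$.

Now define, in the original units,
\begin{align*}
\rho_1&=\max\Big(r^{d+1}\rho,\ \max_Q\big(h\lambda_Q-\dist(\cdot,\cH_Q)\big)\Big),\\
\rho'&=\min\Big(\rho_1,\ \min_{\text{jumps}}\big(r\lambda_Q\Lambda^{-1}+\dist(\cdot,\tilde Z)\big)\Big),
\end{align*}
where $\lambda_Q$ is the size of the box concerned. These functions are $1$-Lipschitz, and $\rho'\lesssim h\rho$. By \eqref{u3}, $\rho_1[u_3]_{m+2,\rho_1}\lesssim r\beta$.

Return to normalized units. Choose $\kappa>0$ small depending on $\mu$, and then $\Lambda$ large. Within distance $\kappa$ of $\tilde Z_0$, $\rho'$ is the rescaled function $\varrho$ of Proposition~\ref{prop:jump}, and part (ii) gives $\rho'[u']_{m+2,\rho'}\le\beta$. Elsewhere the same bound follows from part (i).

The difference $u'-u$ is supported in the sets $Q^*$ with $\eta_Q>0$, which lie within $\sup\rho$ of $\supp f$. Thus $\rho'$ is a gauge for $u'$. The last bound of Proposition~\ref{prop:step} follows from \eqref{vQ} outside the heavy columns. In the heavy columns it holds because $u'$ is bounded in $C^{m+2}$ by a fixed constant and $\bar\eta\ge r^d$.

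\subsection{The new cost}
Let $\eta'$ be the relative size of $\cE(u')$ for the gauge $\rho'$. Every point falls into one of three cases.
\begin{enumerate}
\item It lies in $\cH$, at distance more than $h/4$ from the sets $\tilde Z_0$. Then $\rho'\sim h$ and $\eta'\lesssim r^{-d}\bar\eta$. In light columns this follows from \eqref{u1}. In heavy columns it holds because $\eta'\lesssim1$.
\item It lies in one of the sets $\tilde\cB$. Then $\rho'\sim r/\Lambda$ and $\eta'\lesssim1\le r^{-d}\bar\eta$.
\item Otherwise $\eta'\lesssim(\rho')^{5/\theta}\bar\eta$.
\end{enumerate}
To verify (3), let $D$ be the distance to the sets $\tilde Z_0$. If $D>h/4$, then $\rho'\gtrsim r^{d+1}$ and we use \eqref{cold}, with $m$ large. If $\kappa\le D\le h/4$, then $D^{d+1}\lesssim\rho'\lesssim D$ and we use \eqref{flat}. In both ranges the passage from $u_3$ to $u'$ is harmless for large $\Lambda$. If $D<\kappa$, then $\eta'\le C_\mu(\rho')^m$ by Proposition~\ref{prop:jump}(iii), which suffices when $m>5/\theta$ and $\kappa$ is small.

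For each new box $Q'$ with $\eta'_{Q'}>0$, choose $z\in Q'^*$ at which the maximum $\eta'_{Q'}$ is attained. Assign $Q'$ to an old box $Q$ with $z\in Q^*$ and $\eta_Q=\bar\eta(z)$. Fix $Q$, a size $\lambda'$ and a time $t$, and sum $(\lambda')^{d-p}(\eta'_{Q'})^\theta$ over the boxes of size $\lambda'$ assigned to $Q$ for which $t\in I_{Q'}$.

In case (1), $\lambda'\sim h$ and there are $O(\mu^d(r/h)^d)=O(\mu^{2d})$ boxes. Since $d\ge4$, they contribute
\[
\lesssim\mu^{2d}h^{d-p}r^{-d\theta}\eta_Q^\theta\le\mu^{2d}r^{(4-p)/2}\eta_Q^\theta\le\mu^{-1}\eta_Q^\theta.
\]
In case (2), $\lambda'\sim r/\Lambda$ and there are at most $C_\mu\Lambda^{d-q}$ boxes. They contribute at most $C_\mu\Lambda^{p-q}\eta_Q^\theta\le\mu^{-1}\eta_Q^\theta$. In case (3), $\lambda'\lesssim h$ and there are $O((\lambda')^{-d})$ boxes. They contribute $\lesssim(\lambda')^{5-p}\eta_Q^\theta$.

The sum is therefore at most $\Theta(\lambda')\eta_Q^\theta$, where $\Theta$ is independent of $Q$ and $t$, and $\sum_{\lambda'}\Theta(\lambda')\lesssim\mu^{-1}$. It vanishes unless $t$ is within $2$ of $I_Q$. Undoing the normalization gives
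\[
\cJ(u',\rho')\lesssim\sum_\lambda\sum_{\lambda'}\Theta(\lambda'/\lambda)\,\lambda^{d-p}\sup_t\sum_{Q\in\mathcal W_\lambda,\ t\in I_Q}\eta_Q^\theta\lesssim\mu^{-1}\cJ(u,\rho).
\]
For large $\mu$ this proves Proposition~\ref{prop:step}. \qed

\section{A solution with zero initial datum}

\subsection{Proof of Theorem~\ref{thm:four}}
Replace $\Omega$ by a relatively compact open subset containing $\supp\cE(v)$. A sufficiently small constant is then a gauge for $v$, with finite cost. Proposition~\ref{prop:step} gives functions $u^{(j)}$, with $u^{(0)}=v$, and gauges $\rho^{(j)}$, such that $\cJ(u^{(j)},\rho^{(j)})\le C2^{-j}$.

For $|\alpha|\le2$ the exponent $p/(1+|\alpha|)$ exceeds $1$, hence exceeds $\theta$. So \eqref{Jint} gives
\[
\sup_t\int\big|\partial^\alpha(u^{(j+1)}-u^{(j)})\big|^{p/(1+|\alpha|)}dx+\sup_t\int|\cE(u^{(j)})|^{p/3}dx\le C2^{-j}.
\]
Thus $u^{(j)}-v$ converges in
\[
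C^0(\R,L^p\cap W^{1,p/2}\cap W^{2,p/3})\cap C^1(\R,L^{p/3})
\]
to a function $w$ supported in $\bar\Omega$. Complex interpolation between $L^p$ and $W^{1,p/2}$, with parameter $p/2-1$, gives $w\in C^0(\R,H^{p/2-1})$. Every term of $\cE(u^{(j)})$ converges in $L^{p/3}$, so $\cE(v+w)=0$. \qed

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor}}
We use Theorem~\ref{thm:four} with $p$ close to $4$ if $d\ge4$, and Theorem~\ref{thm:three}, proved below, if $d=3$.

Let $\cO$ be the prescribed open set. Choose $\chi\in C_c^\infty(\cO)$ equal to $1$ near a closed ball $B$, and put $v=\chi e^{i\omega t}$. Since $e^{i\omega t}$ is a solution, $\cE(v)$ has compact support in $\Omega=\cO\setminus B$. The resulting solution $v+w$ has compact support in $\cO$, and equals $e^{i\omega t}$ on $B$.

For the corollary, let $v$ be a smooth function which agrees near $t=0$ and near $t=1$ with the local smooth solutions through $u_0$ and $u_1$. Take $\Omega=(0,1)\times\T^d$. \qed

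\subsection{Proof of Proposition~\ref{prop:mass}}
Let the subscript $\epsilon$ denote mollification in $x$. Then
\[
\partial_tu_\epsilon=i\Delta u_\epsilon+i\omega(|u|^2u)_\epsilon\in L^1([0,1],L^2),
\]
and
\[
\frac d{dt}\|u_\epsilon\|_2^2=-2\omega\operatorname{Im}\int\bar u_\epsilon\,(|u|^2u)_\epsilon\,dx.
\]
If $u\in L^4$, the right side tends to zero in $L^1([0,1])$.

If $u\in L^2([0,1],H^1)$, we renormalize in the manner of \cite{dl}. Put
\[
\Phi_K(u)=2K^2\big((1+|u|^2/K^2)^{1/2}-1\big),\qquad G_K(u)=(1+|u|^2/K^2)^{-1/2}u.
\]
Then
\[
\frac d{dt}\int\Phi_K(u_\epsilon)\,dx=2\operatorname{Im}\int\Big(\nabla\overline{G_K(u_\epsilon)}\cdot\nabla u_\epsilon-\omega\,\overline{G_K(u_\epsilon)}\,(|u|^2u)_\epsilon\Big)dx.
\]
Integrate in time and let $\epsilon\to0$. The second term disappears, because $G_K$ is bounded, $|u|^3$ is integrable, and $\overline{G_K(u)}\,u$ is real. Now let $K\to\infty$. By dominated convergence $\nabla G_K(u)\to\nabla u$ in $L^2$ and $\Phi_K(u)\to|u|^2$ in $L^1$. So the first term disappears too, and the mass is constant. \qed

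\section{The variant for dimension three}

In dimension three, shrinking a function by the scaling of the equation makes it small in $H^s$ for every $s<\frac12$. It is therefore enough to control $L^3$ norms of perturbations and $L^1$ norms of forces, and no cascade is needed. The $L^3$ bound does require that all three waves of a single collision focus at both ends. We arrange this by letting them converge on an axis. In this section $L^p$ norms are taken over space-time.

\subsection{A building block}

\begin{lemma}\label{lem:block}
There exist $\Psi\in C_c^\infty(\R\times\R^3)$ with integral $1$, and $C<\infty$, with the following property. For every $c\in\mathbb C$ with $|c|\le1$, and every $\lambda\ge C$, there is a smooth $W$ supported in $\{|t|\le C/\lambda,\ |x|\le C\}$ such that
\[
\|\cE(W)-c\lambda\Psi(\lambda t,x)\|_{L^1}\le C\lambda^{-1/6},\qquad\|W\|_{L^3}^3\le C|c|,\qquad\sup_t\|W(t)\|_{H^1}\le C\lambda^2.
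\]
\end{lemma}

\begin{proof}
Put $\tau=\lambda t$ and $\varrho=(x_1^2+x_2^2)^{1/2}$. Away from the axis $\varrho=0$, the functions
\[
y_1=1+\frac{1-\varrho+x_3}{\sqrt2},\qquad y_2=2+\frac{1-\varrho-x_3}{\sqrt2}
\]
have orthonormal gradients. For $n\in\Z^2$ let
\[
\phi_n=\frac{n_1y_1^2}{4(\tau+1)}+\frac{n_2y_2^2}{4(\tau+2)}.
\]
For an amplitude $a(\tau,x)$,
\[
L(ae^{i\lambda\phi_n})=\big(-\lambda^2D_na+i\lambda T_na+\Delta a\big)e^{i\lambda\phi_n},
\]
where
\[
T_n=\partial_\tau+2\nabla\phi_n\cdot\nabla+\Delta\phi_n,\qquad D_n=\sum_{l=1,2}n_l(n_l-1)\frac{y_l^2}{4(\tau+l)^2}.
\]
Let $x_*=(1,0,0)$. Then $D_n=0$ for $n\in E\cup\{0\}$, and $D_n>0$ near $(0,x_*)$ for all other $n$.

For $n\in E$, the rays of $T_n$ are straight lines in the half-planes through the axis. The ray through $(0,x_*)$ is $y=(1,2)+\tau n$. It meets the axis transversally at $\tau=\sqrt2/(n_1+n_2)$. Backward in time it reaches a focus in just one of $y_1,y_2$, at $\tau_n=-1$ if $n_1=1$ and at $\tau_n=-2$ otherwise. These three rays meet only at $(0,x_*)$.

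With $J_n=(1+\tau)^{n_1}(1+\tau/2)^{n_2}$, the operator $(\varrho J_n)^{1/2}T_n(\varrho J_n)^{-1/2}$ is differentiation along rays. For $n\in E$, let $a_n$ solve $T_na_n=0$, with datum at $\tau=0$ a nonnegative bump function supported close to $x_*$. Set $a_n=0$ for other $n$, and form $N_n$ as in \eqref{modes}. Two of the $a_n$ overlap only near $(0,x_*)$. We normalize the bump so that $\Psi=N_0=2a_{e_1}a_{e_2}a_{e_1+e_2}$ has integral $1$.

Define correctors by
\[
iT_na'_n=-\omega N_n,\quad a'_n|_{\tau=0}=0\quad(n\in E),\qquad
a_n'=\frac{\omega N_n}{\lambda D_n}\quad(n\notin E\cup\{0\}).
\]
For $n\in E$, both $a_n$ and $a'_n$ are supported in a narrow bundle of rays, on which $\nabla\phi_n$ is bounded. Put $\mathsf d=\min(\tau-\tau_n,\varrho,\frac12)$. The part of the bundle where $\mathsf d\le\kappa$ has measure $O(\kappa^2)$ in $(\tau,x)$. Integration along rays gives, for $|\gamma|\le2$,
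\[
|\partial_x^\gamma a_n|\lesssim\mathsf d^{-1/2-|\gamma|},\qquad|\partial_x^\gamma a'_n|\lesssim\mathsf d^{-1/2-|\gamma|}\log(1/\mathsf d).
\]
Here the logarithm comes from $\int(\varrho J_n)^{-1}d\tau$, since $N_n=|a_n|^2a_n$ away from $(0,x_*)$.

Let $\chi_n=\chi(\lambda(\tau-\tau_n))\chi(\lambda\varrho)$, where $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Put $\chi_n=1$ for $n\notin E$. With $A=(|c|\lambda)^{1/3}$, define $W=W^0+W'$ by
\[
W^0=A\sum_{n\in E}\chi_na_ne^{i\lambda\phi_n},\qquad W'=|c|\sum_{n\ne0}\chi_na'_ne^{i\lambda\phi_n}.
\]
Since $dt=d\tau/\lambda$ and $\mathsf d^{-3/2}\log^3(1/\mathsf d)$ is integrable, $\|W^0\|_{L^3}^3\lesssim|c|$ and $\|W'\|_{L^3}\lesssim|c|\lambda^{-1/3}$. The $H^1$ bound is immediate.

The correctors cancel all modes $n\ne0$ of $\omega|W^0|^2W^0$, except where a cutoff differs from $1$. What remains of $\cE(W)-\omega|c|\lambda\Psi$ is estimated in $L^1$ as follows.
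\begin{itemize}
\item The terms in which $T_n$ falls on $\chi_n$, and the terms $\Delta(\chi_na_n)$ and $\Delta(\chi_na_n')$ with $n\in E$, give $O((A+\log\lambda)\lambda^{-1/2})$.
\item The terms $A^3(\chi_n^3-\chi_n)|a_n|^2a_n$ give $O(\lambda^{-1/2})$.
\item The terms $(i\lambda T_n+\Delta)a_n'$ with $n\notin E$ give $O(\lambda^{-1})$.
\item The difference $|W|^2W-|W^0|^2W^0$ gives $O(\lambda^{-1/3})$, by H\"older's inequality.
\end{itemize}
The total is $O(\lambda^{-1/6})$. Multiplication of $W$ by a unimodular constant turns $\omega|c|$ into $c$.
\end{proof}

\subsection{The iteration}

\begin{proposition}\label{prop:three}
There is an absolute constant $C$ with the following property. Let $d=3$, let $u\in C^\infty(\Omega)$, and let $f=\cE(u)$ have compact support in $\Omega$. For any $0\le s<\frac12$ and $\epsilon>0$ there is $w\in C_c^\infty(\Omega)$ such that
\[
\|\cE(u+w)\|_{L^1}\le\epsilon,\qquad\sup_t\|w(t)\|_{H^s}\le\epsilon,\qquad\|w\|_{L^3}^3\le C\|f\|_{L^1}.
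\]
\end{proposition}

\begin{proof}
Assume that $f\ne0$. Let $\mu\to\infty$ through the integers, and put $\lambda=\mu^{30}$ and $r=\mu^{-b}$, where $b(\frac12-s)>70$. Define $H$ by \eqref{H}, with the lattice $\mu^{-1}\Z^3$ and with $\psi=\int\Psi\,d\tau$. Put $v=f\Delta^{-1}(H-1)$.

The gradient of the periodic Green function is integrable, so \eqref{param} gives
\[
\|Lv+f-fH\|_{L^1}=O(\mu^{-1}).
\]
The Fourier coefficients of $H$ are bounded, and decay rapidly beyond frequency $1/r$. Hence $\sup_t\|v(t)\|_{H^{1/2}}^2=O(\mu^{-3}\log\mu)$. In particular $v\to0$ in $L^3$.

Partition time into intervals $I_l$ of length $r^2/\mu$, with midpoints $t_l$. For each $l$ and each lattice point $\xi$, take the block $W$ of Lemma~\ref{lem:block} with $c=c_{l,\xi}=-\mu^{-4}f(t_l,\xi)$. Form
\[
r^{-1}W\Big(\frac{t-t_l}{r^2},\frac{x-\xi}r\Big),\qquad r^{-3}c_{l,\xi}\,\lambda\Psi\Big(\frac{\lambda(t-t_l)}{r^2},\frac{x-\xi}r\Big),
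\]
and let $V$ and $\Pi$ be their respective sums. There are $O(\mu^4r^{-2})$ nonzero blocks, with disjoint supports. Rescaling multiplies $L^1$ norms of forces, and cubes of $L^3$ norms, by $r^2$. Therefore
\[
\|\cE(V)-\Pi\|_{L^1}=O(\mu^4\lambda^{-1/6})\to0,\qquad\|V\|_{L^3}^3\le C\sum r^2|c_{l,\xi}|\to C\|f\|_{L^1}.
\]
At any time $O(\mu^3)$ blocks are present, so $\sup_t\|V(t)\|_{H^s}=O(\mu^3r^{1/2-s}\lambda^2)\to0$.

Let $\tilde f$ equal $f(t_l,\xi)$ for $t\in I_l$ and $x$ in the component of $\supp H$ belonging to $\xi$. Then $\|(f-\tilde f)H\|_{L^1}\to0$. By the choice of $c_{l,\xi}$, the function $\tilde fH+\Pi$ has zero time integral over each $I_l$. Put
\[
v'=i\int_{-\infty}^t(\tilde fH+\Pi)\,dt',
\]
so that $i\partial_tv'=-\tilde fH-\Pi$. We have $|\partial_x^\gamma v'|\lesssim\mu^{-4}r^{-1-|\gamma|}$, and $v'(t)$ is supported in $O(\mu^3)$ balls of radius $O(r)$. Hence $\|\Delta v'\|_{L^1}=O(\mu^{-1})$, and $v'\to0$ in $L^3$ and in $C^0(\R,H^s)$.

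Let $w=v+v'+V$. The function $V$ is bounded in $L^3$ and the measure of its support tends to zero, while $v+v'\to0$ in $L^3$. So
\[
|u+w|^2(u+w)-|u|^2u-|V|^2V\to0\quad\text{in }L^1.
\]
Adding the preceding estimates gives $\cE(u+w)\to0$ in $L^1$. For large $\mu$, $w$ has compact support in $\Omega$. It is smooth in $x$ and Lipschitz in $t$, and a sufficiently fine mollification in $t$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:three}}
Replace $\Omega$ by a relatively compact open subset containing $\supp\cE(v)$. Starting from $v$, apply Proposition~\ref{prop:three} repeatedly, with $\epsilon=2^{-j}$ and $s=\frac12-2^{-j}$ at the $j$-th step. The increments are summable in $L^3$, and in $C^0(\R,H^s)$ for each $s<\frac12$. Let $w$ be their sum. The cubic terms converge in $L^1$ and the driving forces tend to zero in $L^1$. Hence $\cE(v+w)=0$ in the sense of distributions. \qed

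\end{document}
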